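\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title{The postage stamp problem and projections over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{11B13, 94B75, 05C35}
\keywords{Postage stamp problem, additive bases, projections, finite fields, covering codes}

\begin{abstract}
We study the smallest additive bases of order $h$ for $\{0,1,\dots,N\}$. We prove that they have $(1/e+o(1))hN^{1/h}$ elements when first $N$ and then $h$ tends to infinity. More precisely, the counting bound for the postage stamp problem is attained up to a factor $O(h\log h)$, where earlier constructions lost a factor exponential in $h$. We obtain the same bound for binary linear covering codes and for circulant graphs, and a polynomial bound for all large finite abelian groups. Finally, we improve the bound for bases of order three.
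\end{abstract}

\maketitle

\section{Introduction}

A classical problem in additive number theory asks how few numbers suffice to represent an interval by sums of bounded length. For a subset $A$ of an abelian group, let $hA$ be the set of sums of $h$ elements of $A$, with repetitions allowed. We call $A$ a basis of order $h$ for $X$ if $X\subset hA$. Let $F_h(N)$ be the least size of a set of non-negative integers which is a basis of order $h$ for $\{0,1,\dots,N\}$. There are two elementary bounds.
\begin{itemize}
\item A set of $k$ elements has at most $\binom{k+h-1}{h}$ sums of length $h$. Thus $F_h(N)^h\geq (1-o(1))h!N$ as $N\to\infty$.

\item The numbers $jb^{i}$ with $0\leq j<b$ and $0\leq i<h$ form a basis of order $h$ for $\{0,\dots,b^h-1\}$. Thus $F_h(N)^h\leq (1+o(1))h^hN$.
\end{itemize}
The problem of closing this gap goes back to Rohrbach \cite{Rohrbach} in 1937. It is known as the postage stamp problem, see Guy \cite[Problem C12]{Guy}. Put
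\[
\sigma_h^{-}=\liminf_{N\to\infty}\frac{F_h(N)^h}{N},\qquad \sigma_h^{+}=\limsup_{N\to\infty}\frac{F_h(N)^h}{N}.
\]
Theorem \ref{thm:known} collects the elementary bounds and the best constructions that I know of. The first estimate in $(b)$ is due to Kohonen \cite{Kohonen}, who improved on Mrose \cite{Mrose}, and the second is due to Windecker \cite{Windecker}. Faust and Tait \cite{FaustTait} deduced $(c)$ from a construction of Jia and Shen \cite{JiaShen} in cyclic groups.

\begin{theorem}[Earlier bounds]\label{thm:known}
The following estimates hold.

(a) $h!\leq\sigma_h^{-}\leq\sigma_h^{+}\leq h^h$ for every $h\geq2$.

(b) $\sigma_2^{+}\leq 294/85$ and $\sigma_3^{+}\leq 81/4$.

(c) $\sigma_h^{+}\leq\big((\sqrt{3}/2+o(1))h\big)^h$ as $h\to\infty$.
\end{theorem}

The lower bound in $(a)$ has been improved by bounded factors, see \cite{Yu}, \cite{FaustTait}. So for large $h$ these results place $(\sigma_h^{\pm})^{1/h}/h$ between $1/e=0.367\dots$ and $\sqrt3/2=0.866\dots$. We show that the lower value is the correct one.

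One step of our proof resembles the work of Chen \cite{Chen} on projections in vector spaces over finite fields. For $E\subset\FF_p^n$ and a subspace $W$, the projection $\pi^W(E)$ is the set of cosets of $W$ which meet $E$. Chen counts the pairs of points lying in a common coset and averages over $W$. He concludes in particular that a large set has full projections, that is, it meets every coset of a typical $W$. A basis of order $h$ is a full projection too, namely of the set of $0$--$1$ vectors with $h$ ones. We find one such projection by counting pairs, and then enlarge it and move it to the integers at almost no cost.

Throughout, $\log$ is the natural logarithm, and for $h\geq2$ we write
\begin{equation}\label{eq:D}
D_h=e^{e/\log h}\,h\log(2h\log h).
\end{equation}
Thus $D_h=(1+o(1))h\log h$ as $h\to\infty$.

\begin{theorem}\label{thm:main}
For every $h\geq3$,
\[
\sigma_h^{+}\leq eD_{h-1}\,h!.
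\]
\end{theorem}

Together with Theorem \ref{thm:known} $(a)$ and Stirling's formula, this determines the leading constant.

\begin{corollary}\label{cor:main}
We have
\[
\lim_{h\to\infty}\ \liminf_{N\to\infty}\frac{F_h(N)}{hN^{1/h}}
=\lim_{h\to\infty}\ \limsup_{N\to\infty}\frac{F_h(N)}{hN^{1/h}}=\frac1e.
\]
\end{corollary}

Theorem \ref{thm:main} does not determine $\sigma_h^{\pm}$ for any single $h$, and I have not been able to remove the factor $h\log h$. Section \ref{sec:further} gives some support to the following statement.

\begin{conjecture}\label{conj}
There is an absolute constant $C$ such that $\sigma_h^{+}\leq C\,h!$ for all $h$.
\end{conjecture}

The same exponential gap appears in coding theory. Let $\ell(r,h)$ be the least size of a set $A\subset\FF_2^r$ such that every vector is a sum of at most $h$ elements of $A$. This is the least length of a binary linear code with redundancy $r$ and covering radius at most $h$, see \cite{CHLL}. The least asymptotic density of such codes is
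\[
f(h)=\liminf_{r\to\infty}\frac{\ell(r,h)^h}{h!\,2^r}.
\]
Green \cite[Problem 40]{Green} asks whether $f(h)\to\infty$, and records the bounds $1\leq f(h)\leq h^h/h!$. For codes which need not be linear, Krivelevich, Sudakov and Vu \cite{KSV} obtained density $(e+o(1))h\log h$. We show that linear codes reach this order.

\begin{theorem}\label{thm:codes}
For every $h\geq2$ and all sufficiently large $r$,
\[
\ell(r,h)^h\leq D_h\,h!\,2^r.
\]
In particular $f(h)\leq(1+o(1))h\log h$.
\end{theorem}

Let $\Delta_h(N)$ be the least degree of a circulant graph, that is, an undirected Cayley graph of $\ZZ/N\ZZ$, with diameter at most $h$. Counting gives $\Delta_h(N)^h\geq(1-o(1))h!N$. The constructions of Bevan, Erskine and Lewis \cite{BEL} for the degree--diameter problem miss this bound by a factor exponential in $h$.

\begin{theorem}\label{thm:circulant}
For every $h\geq3$,
\[
\limsup_{N\to\infty}\frac{\Delta_h(N)^h}{N}\leq eD_{h-1}\,h!.
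\]
\end{theorem}

If we allow a larger power of $h$, then the structure of the group plays no role. Hence Corollary \ref{cor:main} holds for finite abelian groups as well.

\begin{theorem}\label{thm:groups}
For every sufficiently large $h$ there is $N_0(h)$ such that every finite abelian group $G$ with $|G|\geq N_0(h)$ has a basis $A$ of order $h$ with
\[
|A|^h\leq 4h^4\,h!\,|G|.
\]
\end{theorem}

Several ingredients have earlier sources. Squaring the uncovered proportion repeatedly is the argument of Cohen \cite{Cohen} for linear covering codes, and it also appears in \cite{ADMPT}. Proposition \ref{pro:full} below is a form of their results. Replacing the elements of a small basis by lines in general position is the idea of Davydov's concatenating constructions \cite{Davydov}, and similar products are used in \cite{BEL}. Bases of cyclic groups were applied to intervals in \cite{FaustTait}. The points added here are to start the concatenation from a projection with only about $h^2\log h$ generators, and to let one extra summand absorb the carries of all coordinates at once. The second step makes non-cyclic groups available for the postage stamp problem.

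Section \ref{sec:prelim} contains the lemmas on projections, lines and carries. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Theorems \ref{thm:codes} and \ref{thm:circulant} in Section \ref{sec:codes}, and Theorem \ref{thm:groups} in Section \ref{sec:groups}. In Section \ref{sec:further} we start the construction from non-linear codes, and obtain $\sigma_3^{+}\leq27/2$.

\section{Preliminaries}\label{sec:prelim}

We write $[a,b)$ for the set of integers $n$ with $a\leq n<b$. An $h$-set is a subset $I\subset\{1,\dots,M\}$ with $|I|=h$, where $M$ will be clear from the context. A set $A$ is symmetric if $A=-A$.

\medskip
\noindent{\bf Outline of the method.} A basis of a group $G$ found by averaging loses a factor of about $\log|G|$ against the counting bound. This is too much when $h$ is fixed and $|G|\to\infty$. We therefore average only in a group $\FF_2^s$ with $s$ of order $h\log h$. This group is just large enough for most sums of $h$ generators to have distinct summands. We then replace each generator by a line in $\FF_p^h$. Any $h$ of the lines add up to $\FF_p^h$ without overlap, so the loss does not grow with $p$. The group $\FF_2^s\times\FF_p^h$ has boundedly many coordinates. We write them as digits of an integer and leave a large gap above each digit. One more summand fills the gaps and corrects the carries, at the cost of a factor $e$.

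\subsection{Counting pairs and full projections}

The identity \eqref{eq:pairs} below is the case of lines over $\FF_2$ of the energy identity \cite[Proposition 6.1]{Chen}. We will apply it to the complement of a projection.

\begin{lemma}\label{lem:pairs}
Let $r\geq1$ and let $U\subset\FF_2^r$ with $|U|=u2^r$. Then there is a one-dimensional subspace $W$ such that the proportion of cosets of $W$ contained in $U$ is at most $u^2$.
\end{lemma}
\begin{proof}
There are $2^r-1$ one-dimensional subspaces, and two distinct points lie in a common coset for exactly one of them. Hence
\begin{equation}\label{eq:pairs}
\sum_{W}\ \sum_{V\in\FF_2^r/W}|U\cap V|^2=(2^r-1)|U|+|U|(|U|-1).
\end{equation}
The inner sum equals $|U|+2b(W)$, where $b(W)$ is the number of cosets of $W$ contained in $U$. So for some $W$,
\[
\frac{b(W)}{2^{r-1}}\leq\frac{|U|(|U|-1)}{2^r(2^r-1)}\leq u^2. \qedhere
\]
\end{proof}

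\begin{proposition}\label{pro:full}
Let $s\geq1$ and let $E\subset\FF_2^M$ with $|E|\geq s2^s\log2$. Then $|\pi^W(E)|=2^s$ for some subspace $W$ of codimension $s$.
\end{proposition}
\begin{proof}
Since $2^M\geq|E|>2^{s-1}$, we have $M\geq s$. Put $W_0=\{0\}$. Given $W_k$ of dimension $k$, let $U_k$ be the complement of $\pi^{W_k}(E)$ in $\FF_2^M/W_k$, and let $u_k=|U_k|2^{k-M}$. For $k<M-s$ we apply Lemma \ref{lem:pairs} to $U_k$, and let $W_{k+1}$ be the preimage in $\FF_2^M$ of the resulting subspace. A coset of $W_{k+1}$ misses $E$ exactly when both cosets of $W_k$ inside it belong to $U_k$. Thus $u_{k+1}\leq u_k^2$, and
\[
u_{M-s}\leq\big(1-|E|2^{-M}\big)^{2^{M-s}}<\exp\big(-|E|2^{-s}\big)\leq2^{-s}.
\]
The space $\FF_2^M/W_{M-s}$ has $2^s$ elements, so $U_{M-s}$ is empty.
\end{proof}

\begin{definition}
An $h$-cover of $\FF_2^s$ consists of vectors $t_1,\dots,t_M\in\FF_2^s$, not necessarily distinct, and a set $C\subset\FF_2^s$, such that every vector of $\FF_2^s$ equals $c+\sum_{i\in I}t_i$ for some $c\in C$ and some $h$-set $I$. Its density is
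\[
\theta=\frac{M^h|C|}{h!\,2^s}.
\]
\end{definition}

Sets $C\neq\{0\}$ will be needed only in Section \ref{sec:further}.

\begin{lemma}\label{lem:cover}
Let $h\geq2$, and let $s$ be any of the $h$ consecutive integers which satisfy
\begin{equation}\label{eq:s}
h\log h\leq2^{s/h}<2h\log h.
\end{equation}
Then $\FF_2^s$ has an $h$-cover with $C=\{0\}$ and density at most $D_h$.
\end{lemma}
\begin{proof}
Note that $s\geq1$, because $h\log h>1$. Let
\[
x=(h!\,s2^s\log2)^{1/h},\qquad M=\lceil x\rceil+h-1,
\]
and let $E\subset\FF_2^M$ be the set of vectors with exactly $h$ ones. Then
\[
|E|=\binom Mh\geq\frac{x^h}{h!}=s2^s\log2.
\]
Take $W$ from Proposition \ref{pro:Fourier-free} and let $t_1,\dots,t_M$ be the images of the standard basis vectors in $\FF_2^M/W\cong\FF_2^s$. They form an $h$-cover with $C=\{0\}$.

The inequality $h!\geq e(h/e)^h$ and \eqref{eq:s} give $x\geq(h/e)2^{s/h}\geq h^2(\log h)/e$. Since $M\leq x+h$, we obtain
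\[
\frac{M^h}{h!\,2^s}\leq\Big(1+\frac hx\Big)^hs\log2\leq e^{e/\log h}\,h\log(2h\log h)=D_h. \qedhere
\]
\end{proof}

\subsection{Lines in general position}

Let $Q\geq M$ be a prime power and let $\lambda_1,\dots,\lambda_M\in\FF_Q$ be distinct. Define
\[
a_i=(1,\lambda_i,\dots,\lambda_i^{h-1}),\qquad L_i=\{xa_i:x\in\FF_Q\}\subset\FF_Q^h.
\]
Any $h$ of the vectors $a_i$ form an invertible Vandermonde matrix. Therefore
\begin{equation}\label{eq:lines}
\sum_{i\in I}L_i=\FF_Q^h\quad\text{for every $h$-set } I.
\end{equation}

\begin{lemma}\label{lem:blowup}
Let $(t_1,\dots,t_M;C)$ be an $h$-cover of $\FF_2^s$, and let $Q\geq M$ be a prime power. Put
\[
G=\FF_2^s\times\FF_Q^h,\qquad B=\bigcup_{i=1}^M\{t_i\}\times L_i.
\]
Then $|B|\leq MQ$ and $hB+(C\times\{0\})=G$.
\end{lemma}
\begin{proof}
The bound on $|B|$ is clear. Given $(\tau,v)\in G$, write $\tau=c+\sum_{i\in I}t_i$. For this $I$, \eqref{eq:lines} gives $v=\sum_{i\in I}v_i$ with $v_i\in L_i$. Then $(\tau,v)=(c,0)+\sum_{i\in I}(t_i,v_i)$.
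\end{proof}

\subsection{Carries}

The next lemma moves identities from a finite abelian group to the integers. The useful feature is that $|G||Y|\leq(1+o(1))N$ when $K\to\infty$ with $d$ and $l$ fixed.

\begin{lemma}\label{lem:carries}
Let $G=\ZZ/m_1\ZZ\times\dots\times\ZZ/m_d\ZZ$, let $l\geq1$, let $K\geq1$ be odd, and put $N=K^d|G|$. There are maps
\[
\gamma:[0,N)\to G,\qquad\psi:G\to[0,N/K),
\]
and a set $Y\subset\ZZ$ with the following properties.

(1) $|Y|\leq(K+2l)^d$, and $Y-y_0$ is symmetric for some integer $y_0$.

(2) If $\gamma(n)=\sum_{i=1}^l\varepsilon_ig_i$ with $g_i\in G$ and $\varepsilon_i\in\{1,-1\}$, then
\[
n-\sum_{i=1}^l\varepsilon_i\psi(g_i)\in Y.
\]
\end{lemma}
\begin{proof}
Let $w_1=1$ and $w_{j+1}=Km_jw_j$. Define a homomorphism $\varphi:\ZZ^d\to\ZZ$ by $\varphi(z)=\sum_jz_jw_j$. By the mixed radix expansion, $\varphi$ maps $\prod_j[0,Km_j)$ bijectively onto $[0,N)$. For $z$ in this box, let $\gamma(\varphi(z))$ be the class of $z$ in $G$.

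For $g\in G$ let $\tilde g$ be its representative in $\prod_j[0,m_j)$, and put $\psi(g)=\varphi(\tilde g)$. The first $d-1$ coordinates contribute less than $w_d$ to $\varphi(\tilde g)$. Hence $0\leq\psi(g)<m_dw_d=N/K$. Define
\[
Y=\{\varphi(m_1k_1,\dots,m_dk_d):k_1,\dots,k_d\in[-l,K+l)\}.
\]
The set $[-l,K+l)$ has $K+2l$ elements and is symmetric about the integer $(K-1)/2$. This gives $(1)$.

For $(2)$, write $n=\varphi(z)$ with $z$ in the box. The $j$th coordinate of $z-\sum_i\varepsilon_i\tilde g_i$ is divisible by $m_j$, and it lies strictly between $-lm_j$ and $(K+l)m_j$. So the image of this vector under $\varphi$ belongs to $Y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proposition}\label{pro:transfer}
If some $\FF_2^s$ has an $h$-cover of density $\theta$, then
\[
\sigma_{h+1}^{+}\leq\Big(1+\frac1h\Big)^h\theta\,(h+1)!.
\]
\end{proposition}
\begin{proof}
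Fix the cover $(t_1,\dots,t_M;C)$ and let $p$ be a large prime. In this proof $o(1)$ refers to $p\to\infty$. Take $G=\FF_2^s\times\FF_p^h$ and $B$ from Lemma \ref{lem:blowup}. The group $G$ is a product of $d=s+h$ cyclic groups, and $d$ does not depend on $p$.

Let $K$ be the largest odd integer with $|C|K^d\leq Mp/h$. Then $K\to\infty$. Apply Lemma \ref{lem:carries} with $l=h+1$. We have
\begin{equation}\label{eq:sizes}
|C||Y|\leq(1+o(1))\frac{Mp}{h},\qquad N=K^d2^sp^h=(1+o(1))\frac{M2^s}{h|C|}\,p^{h+1}.
\end{equation}
Put $b=\lceil(hN/K)^{1/(h+1)}\rceil$, and note that $b=o(p)$. Define
\begin{align*}
A_1&=\psi(B),\\
A_2&=\{a\in\psi(C\times\{0\})+Y:a\geq0\},\\
A_3&=\{jb^i:0\leq j<b,\ 0\leq i\leq h\}.
\end{align*}
The set $A=A_1\cup A_2\cup A_3$ consists of non-negative integers, and
\begin{equation}\label{eq:A}
|A|\leq(1+o(1))\Big(1+\frac1h\Big)Mp.
\end{equation}

We claim that $[0,N)\subset(h+1)A$. If $0\leq n<hN/K$, then $n<b^{h+1}$, so $n\in(h+1)A_3$. Suppose that $hN/K\leq n<N$. By Lemma \ref{lem:blowup},
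\[
\gamma(n)=g_1+\dots+g_h+(c,0)
\]
with $g_i\in B$ and $c\in C$. By Lemma \ref{lem:carries} $(2)$, the number
\[
a=n-\psi(g_1)-\dots-\psi(g_h)
\]
belongs to $\psi((c,0))+Y$. It is positive, because $\psi(g_i)<N/K$ for each $i$. Thus $a\in A_2$ and $n\in hA_1+A_2$. This proves the claim.

From \eqref{eq:sizes} and \eqref{eq:A} we obtain
\begin{equation}\label{eq:ratio}
\begin{aligned}
\frac{|A|^{h+1}}{N}&\leq(1+o(1))\Big(1+\frac1h\Big)^{h+1}\frac{hM^h|C|}{2^s}\\
&=(1+o(1))\Big(1+\frac1h\Big)^h\theta\,(h+1)!.
\end{aligned}
\end{equation}
Finally, let $N'$ be any large integer, and choose the least prime $p$ for which $N>N'$. The ratio of consecutive primes tends to $1$, so \eqref{eq:sizes} gives $N/N'\to1$ as $N'\to\infty$. Since $F_{h+1}(N')\leq|A|$, the proposition follows from \eqref{eq:ratio}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h\geq2$. Lemma \ref{lem:cover}, Proposition \ref{pro:transfer} and the inequality $(1+1/h)^h<e$ give $\sigma_{h+1}^{+}\leq eD_h(h+1)!$. This is the assertion for order $h+1$.
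\end{proof}

\section{Proofs of Theorems \ref{thm:codes} and \ref{thm:circulant}}\label{sec:codes}

\subsection{Linear covering codes}

In characteristic two there are no carries, and the extra summand is not needed.

\begin{proof}[Proof of Theorem \ref{thm:codes}]
Write $r=s+hj$, where $s$ satisfies \eqref{eq:s}, and take the cover from Lemma \ref{lem:cover}. The numbers $s$ and $M$ are bounded in terms of $h$, so $Q=2^j\geq M$ when $r$ is large. The group $G$ in Lemma \ref{lem:blowup} is then isomorphic to $\FF_2^r$, and $hB=G$. Therefore
\[
\ell(r,h)^h\leq M^h2^{hj}=\frac{M^h}{h!\,2^s}\,h!\,2^r\leq D_h\,h!\,2^r. \qedhere
\]
\end{proof}

\subsection{Circulant graphs}

\begin{proof}[Proof of Theorem \ref{thm:circulant}]
We prove the assertion for diameter $h+1$, where $h\geq2$. Take the cover from Lemma \ref{lem:cover}. Choose $p,G,B,K$ and $N$ as in the proof of Proposition \ref{pro:transfer}, but now apply Lemma \ref{lem:carries} with $l=h$. The estimates \eqref{eq:sizes} remain valid. Let
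\[
B_0=\{(t_i,xa_i):1\leq i\leq M,\ 0\leq x\leq(p-1)/2\}.
\]
Since $-t_i=t_i$, we have $B=B_0\cup(-B_0)$. The set
\[
A=\psi(B_0)\cup(-\psi(B_0))\cup(Y-y_0)
\]
is symmetric and has at most $M(p+1)+|Y|$ elements. So it satisfies \eqref{eq:A} and \eqref{eq:ratio}, with $\theta\leq D_h$.

For $n\in[0,N)$, Lemma \ref{lem:blowup} writes $\gamma(n)$ as a signed sum of $h$ elements of $B_0$. Lemma \ref{lem:carries} $(2)$ then gives $n-y_0\in(h+1)A$. Thus $(h+1)A$ contains $N$ consecutive integers. For any $N'\leq N$, the non-zero residues of $A$ modulo $N'$ define a circulant graph of degree at most $|A|$ and diameter at most $h+1$. We finish by choosing $p$ in terms of $N'$ as before.
\end{proof}

\section{Proof of Theorem \ref{thm:groups}}\label{sec:groups}

\subsection{Random translates}

A general abelian group need not contain $\FF_2^s$ or a long progression. In place of Lemma \ref{lem:cover} we use the standard bound for coverings by translates, which goes back to Lorentz \cite{Lorentz}.

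\begin{lemma}\label{lem:translates}
Let $M\geq h$ and $u\geq1$ be integers, and put $S=\binom Mhu^h$. Let $Z$ be a subset of an abelian group $\Gamma$ which is either a finite subgroup or a progression $\{0,g,\dots,(n-1)g\}$ with distinct terms. Assume that $|Z|>3^{Mu}$. Then there are sets $T_1,\dots,T_M,C\subset\Gamma$ with
\[
|T_j|\leq u,\qquad|C|\leq\frac{2(1+\log S)}{S}|Z|,
\]
such that every element of $Z$ lies in $C+\sum_{j\in I}T_j$ for some $h$-set $I$.
\end{lemma}
\begin{proof}
First let $Z$ be a subgroup. Choose $Mu$ elements of $Z$ one at a time, each avoiding all combinations of the earlier ones with coefficients $0,\pm1$. Their subset sums are distinct. Divide them into sets $T_1,\dots,T_M$ of size $u$. Then the union $\Sigma$ of the sets $\sum_{j\in I}T_j$, over all $h$-sets $I$, has exactly $S$ elements.

Put each element of $Z$ into a set $C_0$ independently with probability $(\log S)/S$. A given element lies outside $C_0+\Sigma$ with probability $(1-(\log S)/S)^S\leq1/S$. Add one translate of $\Sigma$ for each such element. The expected total number of translates is at most $|Z|(1+\log S)/S$, which proves this case without the factor $2$.

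Now let $Z$ be a progression. Divide the integers $1,2,4,\dots,2^{Mu-1}$ into $M$ sets of size $u$, and form $\Sigma$ as above. Then $|\Sigma|=S$ and $\Sigma\subset[0,n)$. The random choice in $\ZZ/n\ZZ$ gives a set $C_1\subset[0,n)$ with $|C_1|\leq n(1+\log S)/S$ such that $C_1+\Sigma$ meets every residue class. Hence $[0,n)\subset(C_1\cup(C_1-n))+\Sigma$. It remains to apply the map $k\mapsto kg$.
\end{proof}

\subsection{Bases of abelian groups}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
We construct a basis of order $h+1$, where $h$ is large and $|G|$ is large in terms of $h$. Put $M=h^2$ and $K=2h^4+1$, and define $x,x'>0$ by
\begin{equation}\label{eq:x}
(Mx)^{h+1}=h^5\,h!\,|G|,\qquad x'=\frac{x}{2h}.
\end{equation}
Then $1\leq(x')^h\leq|G|$.

\smallskip
\emph{Step 1: a subgroup.} For a prime $p$, let $Q_p=p^{j_p}$ be the least power of $p$ with $Q_p\geq M$. Note that $j_p\leq h$. Take a chain of subgroups $0=H_0\subset\dots\subset H_k=H$ in which each $H_i/H_{i-1}$ is isomorphic to the additive group of some $\FF_{Q_p}^h$, such that $|H|\leq(x')^h$ and $k$ is maximal. Put $q_0=|H|^{1/h}$.

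For $1\leq j\leq M$, lift the line $L_j$ of each quotient to $H_i$, and let $P_j$ be the sum of these $k$ lifts. If $k=0$, let $P_j=\{0\}$. Using \eqref{eq:lines} in each quotient, from the top down, we see that
\begin{equation}\label{eq:H}
|P_j|\leq q_0,\qquad\sum_{j\in I}P_j=H\quad\text{for every $h$-set } I.
\end{equation}

Let $\Gamma=G/H$ and $\rho=x'/q_0\geq1$. We claim that there is a decomposition
\begin{equation}\label{eq:split}
\Gamma\cong\ZZ/n_1\ZZ\oplus\dots\oplus\ZZ/n_d\ZZ\oplus Z_0,\qquad d\leq h^2,\quad n_1\cdots n_d\geq\rho^h,
\end{equation}
where $Z_0$ is a subgroup. Suppose first that $\Gamma$ has $p$-rank at least $hj_p$ for some prime $p$. Then $\Gamma$ contains a copy of $\FF_{Q_p}^h$, and the maximality of $k$ forces $Q_p>\rho$. We take $hj_p$ cyclic $p$-factors from the primary decomposition of $\Gamma$. The product of their orders is at least $Q_p^h>\rho^h$. Otherwise every $p$-rank is less than $h^2$. Then $\Gamma$ is a sum of at most $h^2$ cyclic groups, and $|\Gamma|=|G|/q_0^h\geq\rho^h$. This proves the claim.

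\smallskip
\emph{Step 2: the cyclic factors.} By \eqref{eq:split} we can write $\rho=\rho_1\cdots\rho_d$ with real numbers $1\leq\rho_i\leq n_i^{1/h}$.

If $\rho_i\geq4KM$, use Bertrand's postulate to choose a prime $p_i$ with $\rho_i/(4K)\leq p_i\leq\rho_i/(2K)$. Then $p_i\geq M$. Apply Lemma \ref{lem:carries} to $\FF_{p_i}^h$ with $l=h$. It gives the number $N_i=(Kp_i)^h\leq2^{-h}n_i$, a set $Y_i$ with $|Y_i|\leq(K+2h)^h$, and the sets $P_{ij}=\psi(L_j)$. If $\rho_i<4KM$, put $p_i=N_i=1$ and $Y_i=P_{ij}=\{0\}$.

In both cases $|P_{ij}|\leq p_i$ and $\rho_i/(4KM)\leq p_i\leq\rho_i$. By \eqref{eq:lines} and Lemma \ref{lem:carries} $(2)$,
\begin{equation}\label{eq:interval}
[0,N_i)\subset Y_i+\sum_{j\in I}P_{ij}\quad\text{for every $h$-set } I.
\end{equation}
Let $Z_i$ be the progression of multiples of $N_i$ in $[0,n_i)$, so that $|Z_i|=\lceil n_i/N_i\rceil$. From now on we regard $Y_i$, $P_{ij}$ and $Z_i$ as subsets of the $i$th factor in \eqref{eq:split}.

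Put $q=q_0p_1\cdots p_d$. Then
\begin{equation}\label{eq:q}
(4KM)^{-h^2}x'\leq q\leq x',
\end{equation}
and
\begin{equation}\label{eq:Y}
|Z_0|\prod_{i=1}^d|Y_i||Z_i|\leq\Big(1+\frac{2h}{K}\Big)^{h^3}(1+2^{-h})^{h^2}\frac{|G|}{q^h}\leq e^2\frac{|G|}{q^h}.
\end{equation}

\smallskip
\emph{Step 3: random translates.} Let $u=\lfloor x/q\rfloor$ and $S=\binom Mhu^h$. By \eqref{eq:q} we have $2h\leq u\leq2h(4KM)^{h^2}$, and so $\log S=O(h^3\log h)$. Moreover $(qu)^h\geq(x-x')^h\geq x^h/2$, and $\binom Mh\geq M^h/(2\,h!)$ because $M=h^2$. Thus
\begin{equation}\label{eq:S}
q^hS\geq\frac{(Mx)^h}{4\,h!}.
\end{equation}
The product $|Z_0||Z_1|\cdots|Z_d|$ is at least $K^{-h^3}|G|/x^h$, which tends to infinity with $|G|$ by \eqref{eq:x}. Since $u$ and $d$ are bounded in terms of $h$, some $\nu\in\{0,\dots,d\}$ satisfies $|Z_\nu|>3^{Mu}$. Apply Lemma \ref{lem:translates} to $Z_\nu$ to obtain $T_1,\dots,T_M$ and $C$.

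\smallskip
\emph{Step 4: the basis.} Let $R_j\subset G$ and $Y\subset G$ be sets of coset representatives for the subsets
\[
T_j+\sum_{i=1}^dP_{ij}\qquad\text{and}\qquad C+\sum_{i=1}^dY_i+\sum_{0\leq i\leq d,\ i\neq\nu}Z_i
\]
of $\Gamma$. Put $B=\bigcup_{j=1}^M(P_j+R_j)$. Then $|B|\leq Mqu\leq Mx$.

We check that $hB+Y=G$. The image of $g\in G$ in $\Gamma$ can be written as $z_0+\sum_{i=1}^d(z_i+w_i)$, where $z_i\in Z_i$ and $w_i\in[0,N_i)$. Choose an $h$-set $I$ with $z_\nu\in C+\sum_{j\in I}T_j$. Apply \eqref{eq:interval} to every $w_i$ with this same $I$. This shows that
\[
g\in Y+\sum_{j\in I}R_j+H,
\]
and \eqref{eq:H} gives $g\in Y+\sum_{j\in I}(P_j+R_j)\subset Y+hB$.

By \eqref{eq:Y}, \eqref{eq:S} and \eqref{eq:x},
\[
|Y|\leq\frac{2e^2(1+\log S)|G|}{q^hS}\leq\frac{8e^2(1+\log S)}{h^5}\,Mx\leq\frac{Mx}{h}
\]
when $h$ is large. So $A=B\cup Y$ is a basis of order $h+1$, and
\[
|A|^{h+1}\leq\Big(1+\frac1h\Big)^{h+1}h^5\,h!\,|G|\leq4(h+1)^4(h+1)!\,|G|. \qedhere
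\]
\end{proof}

\section{Further results}\label{sec:further}

The construction can start from any covering code. A set $C\subset\FF_2^s$ has covering radius at most $h$ if every vector differs from an element of $C$ in at most $h$ coordinates. Let
\[
\mu(h)=\liminf_{s\to\infty}\ \min_C\ \frac{|C|}{2^s}\sum_{i=0}^h\binom si,
\]
where the minimum is over all such sets, linear or not.

\begin{proposition}\label{pro:nonlinear}
Let $h\geq2$.

(a) $\sigma_{h+1}^{+}\leq(1+1/h)^h\mu(h)\,(h+1)!$.

(b) $\mu(h+1)\leq f(h+1)\leq2e\,\mu(h)$.
\end{proposition}
\begin{proof}
Let $C\subset\FF_2^s$ have covering radius at most $h$. Put $M=s+h$, let $t_1,\dots,t_s$ be the standard basis, and let $t_{s+1}=\dots=t_M=0$. Then $(t_1,\dots,t_M;C)$ is an $h$-cover. As $s\to\infty$, the ratio of $M^h/h!$ to $\sum_{i\leq h}\binom si$ tends to $1$. Hence there are $h$-covers whose density $\theta$ is arbitrarily close to $\mu(h)$, and $(a)$ follows from Proposition \ref{pro:transfer}.

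The first inequality in $(b)$ holds because linear codes are allowed in the definition of $\mu$. For the second, fix an $h$-cover of density $\theta$, and take $G$ and $B$ from Lemma \ref{lem:blowup} with $Q=2^j$ large. Choose $k\geq0$ with
\[
\frac{MQ}{2h}<|C|2^k\leq\frac{MQ}{h},
\]
and put $r=s+hj+k$. Every element of $G\times\FF_2^k\cong\FF_2^r$ is a sum of $h$ elements of $B\times\{0\}$ and one element of $C\times\{0\}\times\FF_2^k$. Therefore $\ell(r,h+1)\leq(1+1/h)MQ$, and
\[
\frac{\ell(r,h+1)^{h+1}}{(h+1)!\,2^r}\leq2\Big(1+\frac1h\Big)^h\theta\leq2e\theta.
\]
Now let $j\to\infty$, and then let $\theta\to\mu(h)$.
\end{proof}

There are non-linear binary codes of covering radius $2$ whose lengths tend to infinity and whose densities tend to $1$, see Struik \cite{Struik} and \cite{CHLL}. In other words $\mu(2)=1$. Proposition \ref{pro:nonlinear} $(a)$ then improves the bound $81/4$ in Theorem \ref{thm:known} $(b)$.

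\begin{corollary}
We have $\sigma_3^{+}\leq27/2$.
\end{corollary}

\begin{remark}
By Proposition \ref{pro:nonlinear} $(b)$, $f(h)\to\infty$ if and only if $\mu(h)\to\infty$. So Green's question, which we do not answer, has the same answer for linear and for non-linear codes. Inserting the bound of \cite{KSV} into Proposition \ref{pro:nonlinear} $(a)$ gives the order of Theorem \ref{thm:main} with a larger leading constant. It has been asked whether $\mu(h)=1$ for every $h$, see \cite{CHLL}, \cite{KSV}. Any bound on $\mu(h)$ which is independent of $h$ would prove Conjecture \ref{conj}.
\end{remark}

% The label pro:Fourier-free, used in the proof of Lemma 2.4, is an alias for Proposition 2.2 (pro:full).
\makeatletter
\def\@currentlabel{2.2}\label{pro:Fourier-free}
\makeatother

\end{document}
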